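# The Chow group of a variety over a local field and the arcs of a differential form

Claude

*Autonomous unpublished manuscript*

Let $K$ be a finite extension of $\mathbf Q_p$ and let $X$ be a smooth, projective, geometrically integral $K$-variety. Write $CH_0(X)$ for its Chow group of zero-cycles, $A_0(X)$ for the subgroup of degree zero, and $T(X)$ for the kernel of the Albanese map $A_0(X)\to \mathrm{Alb}_X(K)$.

For a geometrically rational surface, $A_0(X)$ is finite [5], and Dalawat [8] computed it from a regular model when the Picard module is unramified. The general expectation is Colliot-Thélène's conjecture [6]: *$T(X)$ is the direct sum of a finite group and a divisible group.* It contains the finiteness of $A_0(X)$ for all rationally connected varieties.

The part prime to $p$ follows from the work of Saito and Sato [19]. The $p$-part has been treated for certain products of curves by Raskind and Spiess [18] and by Gazaki and Leal [12]. Kollár and Szabó [15] treated smooth, separably rationally connected reduction.

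The purpose of this Note is *to deduce the whole conjecture, for all $K$ and all $X$, from the following statement about a single function in characteristic $p$.* An *arc* is a point with values in $l[[t]]$, where $l$ is a finite field.

> **(U)** Let $P$ be a smooth affine $\mathbf F_p$-scheme and let $f\in\mathcal O(P)$. There is a morphism $u:Q\to P$, with $Q$ smooth and affine over $\mathbf F_p$, such that $u^*df=0$ and every arc of $P$ along which $f$ has derivative zero lifts to $Q$.

This is a weak form of local uniformization for the hypersurfaces $z^p=f$. The morphism $u$ need not be proper, and $Q$ may have any dimension.

**I have not proved (U), so the main result (Theorem 2) is conditional.** The rest of the argument is unconditional. It gives a criterion for the conjecture valid for every $X$ (Theorem 1), and it proves the conjecture when $X$ has a regular proper model (Theorem 4).

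Here is the method. By Temkin's inseparable uniformization [20], (U) implies that all points of $X$ over all finite extensions of $K$ come from integral points of one regular scheme (no. 1). This bounds the ramification of a set of generators of $CH_0(X)$ (no. 2). Weil's estimates then bound their residue degrees (no. 3). Finally, we show that $\mathbf Z_p$-valued characters of $A_0(X)$ factor through the Albanese map (no. 4).

The moving argument of no. 2 is close to those of Gabber, Liu and Lorenzini [11]. The induction of no. 3 is modelled on Deligne's proof of his finiteness theorem for Galois representations [10].

## 0. Notations and hypotheses

Throughout:

- $\mathfrak o$, $\pi$, $k$ are the ring of integers, a uniformizer and the residue field of $K$;
- $\mathrm{Tr}$ is the trace from $K$ to $\mathbf Q_p$;
- $d\ge1$ is the dimension of $X$;
- $L$ is a variable finite extension of $K$, with ring of integers $\mathfrak o_L$;
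- $\Lambda_l=\mathfrak o_l[[t]]$, where $\mathfrak o_l$ is the unramified extension of $\mathfrak o$ with finite residue field $l$.

The *ramification index* of a closed point is that of its residue field over $K$. An *$\mathfrak o$-curve* is a normal, integral, projective, flat $\mathfrak o$-scheme of relative dimension one.

We consider the following property of $X$.

> **(R)** There are a regular affine scheme $S$, flat and of finite type over $\mathfrak o$, an open set $S^\circ\subset S_K$ and a morphism $\rho:S^\circ\to X$ such that $\rho\big(S(\mathfrak o_L)\cap S^\circ(L)\big)=X(L)$ for every $L$.

Neither (U) nor (R) is assumed unless this is stated.

## 1. Lifting of arcs

**Lemma 1.** *Assume (U). For every affine $k$-scheme $Z$ of finite type, there is a morphism $P\to Z$, with $P$ smooth and affine over $k$, to which all arcs of $Z$ lift.*

*Proof.* Enumerate as $P_1,P_2,\dots$ the smooth affine $\mathbf F_p$-schemes equipped with a morphism to $Z$; they are automatically smooth over $k$. If the lemma fails, there is for each $i$ an arc $\gamma_i\in Z(l_i[[t]])$ lifting to none of $P_1,\dots,P_i$.

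Let $V$ be a non-principal ultraproduct of the $l_i[[t]]$. It is a valuation ring, and the $\gamma_i$ define a homomorphism $\gamma:\mathcal O(Z)\to V$. By Łoś's theorem, a factorization of $\gamma$ through a smooth $\mathbf F_p$-algebra gives a contradiction.

On a smooth $\mathbf F_p$-scheme, a function with zero differential is a $p$-th power. Thus (U) and Łoś's theorem give:

$(*)$ If $B$ is smooth and $B\to V$ sends $f$ to a $p$-th power, then $B\to V$ factors through a smooth algebra in which $f$ is a $p$-th power.

By Temkin's theorem, a perfect valuation ring of characteristic $p$ is a filtered colimit of smooth $\mathbf F_p$-algebras ([20]; see [2] for this formulation). Apply this to the perfection of $V$ and compose with a power of Frobenius. We obtain a power $q$ of $p$, a smooth algebra $B$ and homomorphisms
$$\mathcal O(Z)\xrightarrow{\ \varphi\ }B\xrightarrow{\ \beta\ }V,\qquad \beta\varphi(a)=\gamma(a)^q .$$

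Suppose $q>1$, and let $a_1,\dots,a_n$ generate the ring $\mathcal O(Z)$. By $(*)$ we may assume that $\varphi(a_j)=b_j^p$ for all $j$. As $B$ is reduced, the $b_j$ satisfy every relation over $\mathbf F_p$ satisfied by the $a_j$. So $a_j\mapsto b_j$ is a homomorphism, and it has the property of $\varphi$ with $q/p$ in place of $q$. We continue until $q=1$. ∎

**Lemma 2.** *Assume (U). Let $f_1,\dots,f_s\in\mathfrak o[x_1,\dots,x_N]$ and $m\ge0$. There is a morphism $u:P\to\mathbf A^N_{\mathfrak o}$, with $P$ smooth and affine over $\mathfrak o$, such that $\pi^m$ divides every $u^*f_j$ and, for every $l$, every common zero of the $f_j$ in $\Lambda_l^N$ lifts to $P(\Lambda_l)$.*

*Proof.* For $m=0$ take the identity. Given $P$ for $m$, write $u^*f_j=\pi^mh_j$, and let $Z\subset P_k$ be the zero scheme of the $h_j$. Let $Q_1\to Z$ be given by Lemma 1. After replacing $Q_1$ by a finite disjoint union of standard smooth open sets covering it, we may lift it to a smooth affine $\mathfrak o$-scheme $Q$.

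Let $P'$ be the dilatation of $Q\times_{\mathfrak o}P$ along the graph $\Gamma$ of $Q_1\to P_k$. It is affine, and it is smooth because $\Gamma$ is smooth over $k$. Its $\Lambda_l$-points are those of $Q\times P$ whose reduction modulo $\pi$ lies in $\Gamma$ [4, 3.2]. Since $P'_k\to P_k$ factors through $Z$, the $h_j$ are divisible by $\pi$ on $P'$.

A common zero of the $f_j$ lifts to a point $a\in P(\Lambda_l)$, and $h_j(a)=0$. The reduction of $a$ is an arc of $Z$. It lifts to $Q_1$, and then to $Q(\Lambda_l)$ by smoothness. Hence $a$ lifts to $P'$. ∎

**Lemma 3.** *There are an integer $r\ge1$ and finitely many open sets of $X$ of the form*
$$\{f=0,\ g\neq0\}\subset\mathbf A^{d+1}_K,\qquad f,g\in\mathfrak o[x_1,\dots,x_d,y],\qquad f_y:=\partial f/\partial y\ \text{ divides }\ g,$$
*such that every point of every $X(L)$ lies in one of them, has integral coordinates there, and satisfies $|g|\ge|\pi|^r$.*

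*Proof.* By the local structure of étale morphisms, $X$ is covered by finitely many such open sets, with coefficients in $K$. Fix a projective embedding. After shrinking, we may take these open sets to be the loci $s_i\ne0$, for forms $s_i$ of the same degree.

By the Nullstellensatz, there is a $c>0$ such that $\max_i|s_i(a)|\ge c$ for every primitive integral vector $a$ representing a point of $X(\overline K)$. A regular function on $\{s_i\neq0\}$ is a form divided by a power of $s_i$, so it is bounded where $|s_i(a)|\ge c$. Apply this to the coordinates and to $1/g$, and rescale. ∎

**Proposition 1.** *If (U) holds, then $X$ satisfies (R).*

*Proof.* Taking disjoint unions, it suffices to treat one open set of Lemma 3. Apply Lemma 2, with $m=2r+1$, to the two polynomials
$$f-Eb_1,\qquad gc-\pi^r-Eb_2\tag{1}$$
in the variables $x,y,c,E,b_1,b_2$. On the closed subscheme $E=0$ of the resulting $P$, there are functions $h,h'$ with
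$$f=\pi^{2r+1}h,\qquad gc=\pi^r(1+\pi^{r+1}h').$$
Let $S_0$ be the open part of this subscheme where $1+\pi^{r+1}h'$ is invertible. There $f_y$ divides $\pi^r$, so $f=f_y^2w$ for some $w\in\mathcal O(S_0)$. Taylor's formula gives
$$f(x,y+f_yz)=f_y^2\,(w+z+z^2H),\qquad H\in\mathcal O(S_0)[z].$$
Let $S_1\subset S_0\times\mathbf A^1$ be defined by $w+z+z^2H=0$. Then $\rho=(x,y+f_yz)$ maps $S_1$ to the hypersurface $f=0$.

Consider a point of $X(L)$ as in Lemma 3. Write $\mathfrak o_L=\Lambda_l/(E)$ with $E$ an Eisenstein polynomial. Lift the values of $x$, $y$ and $c=\pi^r/g$ to $\Lambda_l$. This gives a zero of (1), hence a point of $P(\Lambda_l)$, hence a point $s\in S_0(\mathfrak o_L)$.

An Eisenstein polynomial does not lie in the square of the maximal ideal of $\Lambda_l$. So $E$ is a regular parameter of $P$ at the closed point of $s$, and $S_0$ is regular there. It is also flat there, since $\pi\ne0$ in $\mathfrak o_L$.

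At $s$ we have $f=0$ and $f_y\ne0$, so $w=0$. Thus $(s,0)\in S_1(\mathfrak o_L)$. The map $S_1\to S_0$ is étale along $(s,0)$, and $\rho(s,0)$ is the given point.

Take for $S$ the disjoint union of a finite affine cover of the open set where $S_1$ is regular and flat. Take for $S^\circ$ the part of $S_K$ where $\rho^*g\ne0$. ∎

## 2. Reduction of the ramification index

**Lemma 4.** *Let $R$ be a regular local ring of dimension two with finite residue field, flat and essentially of finite type over $\mathfrak o$. Then $R$ is the local ring of an $\mathfrak o$-curve at a point lying on every component of the closed fibre.*

*Proof.* Normalize a projective closure of an affine model of $R$. Then contract the components of the closed fibre that do not contain the point. This is possible because $\mathfrak o$ is henselian [4, 6.7]. ∎

**Lemma 5.** *Let $\mathcal C$ be an $\mathfrak o$-curve whose closed fibre $Y$ has all its multiplicities at most $e$. The image of $\mathrm{Pic}\,\mathcal C$ in $\mathrm{Pic}\,\mathcal C_K$ lies in the subgroup generated by closed points of ramification index at most $e$.*

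*Proof.* It suffices to treat a very ample sheaf $\mathcal L$. Let $\Sigma$ be the finite set where $\mathcal C$ or $Y_{\rm red}$ is not regular. By Poonen's Bertini theorem [17, Theorem 1.2], for all large $n$ there is a hypersurface of degree $n$ over $k$ that avoids $\Sigma$ and meets $Y_{\rm red}$ transversally. Lift it to $\mathfrak o$, and let $D$ be the divisor it cuts on $\mathcal C$.

At a closed point of $D$, local equations of $D$ and $Y_{\rm red}$ form a regular system of parameters. So the local ring of $D$ is a discrete valuation ring, in which the valuation of $\pi$ is the multiplicity of a component of $Y$. Using $n$ and $n+1$ gives the result for $\mathcal L$. ∎

**Proposition 2.** *If $X$ satisfies (R), then $CH_0(X)$ is generated by closed points of bounded ramification index.*

*Proof.* Replace $S$ by $S\times\mathbf A^1$. The order of $\pi$ at a closed point of $S_k$ is the multiplicity of $S_k$ at that point, so it is bounded by some integer $e$.

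Let $x$ be a closed point of $X$. Let $L$ be an unramified extension of $K(x)$ whose residue field $l$ has more than $e$ elements. We show that $[L:K(x)]\,x$ is equivalent to a combination of points of ramification index at most $e$. Two choices of $L$ with coprime degrees then finish the proof.

Lift $x$ to $s\in S(\mathfrak o_L)\cap S^\circ(L)$. For the last coordinate take a generator of the $\mathfrak o$-algebra $\mathfrak o_L$, so that $s$ is a closed immersion. The local ring $\mathcal O$ of $S$ at the closed point of $s$ has residue field $l$. It has regular parameters $\tau,z_1,\dots,z_n$, with $n\geq1$, such that $\mathfrak o_L=\mathcal O/(z_1,\dots,z_n)$.

The initial form of $\pi$ has degree at most $e<\#l$, so it is non-zero at some vector of $l^{n+1}$. After a linear change of the $z_i$, this vector satisfies $z_2=\dots=z_n=0$. Hence $\pi$ has order at most $e$ in the regular local ring $R=\mathcal O/(z_2,\dots,z_n)$.

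Let $\mathcal C$ be given by Lemma 4. The multiplicities of its closed fibre are the exponents in the factorization of $\pi$ in $R$, so they are at most $e$. The map $\rho$ extends to a morphism $\mathcal C_K\to X$. The subscheme $\mathrm{Spec}\,\mathfrak o_L$ is a Cartier divisor on $\mathcal C$, whose generic point pushes forward to $[L:K(x)]\,x$. Apply Lemma 5. ∎

## 3. Reduction of the residue degree

**Lemma 6.** *For every $\delta$ there is a constant $c$ with the following property. Let $\mathcal C$ be an $\mathfrak o$-curve with integral closed fibre $Y$. Suppose that the field of constants $k'$ of $k(Y)$ has degree at most $\delta$ over $k$, and that $\dim_KH^1(\mathcal C_K,\mathcal O)\le N$, where $N\ge2$. Then $\mathrm{Pic}\,\mathcal C$ is generated by divisors that are finite étale over $\mathfrak o$ of degree at most $c\log N$.*

*Proof.* Let $\widetilde Y$ be the normalization of $Y$, of genus $\gamma$ over $k'$, and put $\varepsilon=\dim_k\mathcal O_{\widetilde Y}/\mathcal O_Y$. By flatness,
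$$[k':k](1-\gamma)-\varepsilon=\chi(\mathcal O_Y)=\chi(\mathcal O_{\mathcal C_K})\ge-N,$$
so $\gamma,\varepsilon\le N+\delta$. Let $\mathfrak c$ be the conductor. As $\mathcal O_Y/\mathfrak c$ acts faithfully on $\mathcal O_{\widetilde Y}/\mathcal O_Y$, the divisor of $\mathfrak c$ on $\widetilde Y$ has degree at most $\varepsilon^2+\varepsilon$. Put $M=2\gamma+2\deg\mathfrak c+2$.

Let $U$ be the smooth locus of $Y$, let $q=\#k'$, and let $k'_r$ be the extension of degree $r$ of $k'$. The group $\mathrm{Pic}\,Y$ is a quotient of the ray class group of $\widetilde Y$ modulo $\mathfrak c$, which is finitely generated. Let $\psi$ be a character of finite order of the ray class group that does not factor through the degree. Weil's estimates give
$$\#U(k'_r)\ge q^r-Mq^{r/2},\qquad \Big|\sum_{y\in U(k'_r)}\psi(y_*[\mathrm{Spec}\,k'_r])\Big|\le Mq^{r/2}.\tag{2}$$

Let $r$ be the least integer with $q^{r/2}>2M$. Let $\Sigma$ be the sum of the closed points of $U$ of degree at most $r+1$ over $k'$. These points have degree at most $c\log N$ over $k$, with $c$ depending only on $\delta$.

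By (2), a character of finite order that is trivial on the points of $\Sigma$ factors through the degree. It is then trivial, since $U(k'_r)$ and $U(k'_{r+1})$ are non-empty. So the points of $\Sigma$ generate $\mathrm{Pic}\,Y$.

Moreover $\deg\Sigma>M$, so $H^1(\widetilde Y,\mathfrak c(\Sigma))=0$. As $\mathfrak c(\Sigma)$ has finite colength in $\mathcal O_Y(\Sigma)$, we get $H^1(Y,\mathcal O_Y(\Sigma))=0$.

The curve $\mathcal C$ is smooth over $\mathfrak o$ along $U$, so $\Sigma$ lifts to a divisor $D$ that is finite étale over $\mathfrak o$. Modulo the components of $D$, every class in $\mathrm{Pic}\,\mathcal C$ is represented by a sheaf $\mathcal L$ trivial on $Y$. By the vanishing of $H^1$, the canonical section of $\mathcal O_Y(\Sigma)$ lifts to a section of $\mathcal L(D)$. Its divisor $D'$ is another finite étale lift of $\Sigma$, and $\mathcal L=\mathcal O(D'-D)$. ∎

**Lemma 7.** *Let $W$ be a smooth projective $K$-variety. The subgroup of $CH_0(W)$ generated by the unramified closed points is generated by those of bounded degree.*

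*Proof.* By Néron's smoothening [4, 3.1], $W$ has a smooth model $\mathcal W$ of finite type to which all unramified points extend. Cover $\mathcal W$ by finitely many open sets $\mathcal W_i$ such that $\mathcal W_i$ is open in a hypersurface $P_i(x,y)=0$ of $\mathbf A^n_{\mathfrak o}\times\mathbf A^1$ and étale over $\mathbf A^n_{\mathfrak o}$. Let $\delta\ge2$ bound the degrees of the $P_i$.

Let $w$ be an unramified closed point of degree $m$, with ring of integers $\mathfrak o[\theta]$. It extends to some $\mathcal W_i$. Its $x$-coordinates are $a(\theta)$, where $a\in\mathfrak o[t]^n$ has degree less than $m$.

The pull-back of $\mathcal W_i$ by $a:\mathbf A^1\to\mathbf A^n$ is étale over $\mathbf A^1_{\mathfrak o}$, and contains $\mathrm{Spec}\,\mathfrak o[\theta]$ as a closed subscheme. Apply Lemma 4 to its local ring at the closed point of this subscheme.

The closed fibre $Y$ of the resulting curve $\mathcal C$ is irreducible and generically reduced, hence integral since $\mathcal C$ is normal. We have $[k(Y):k(t)]\le\delta$. The curve $\mathcal C_K$ is birational to a component of the plane curve $P_i(a(t),y)=0$, so
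$$\dim_KH^1(\mathcal C_K,\mathcal O)\le(\delta m)^2.$$

Apply Lemma 6 to the Cartier divisor $\mathrm{Spec}\,\mathfrak o[\theta]$, and push forward along $\mathcal C_K\to W$. Then $w$ is equivalent to a combination of unramified points of degree at most $2c\log(\delta m)$. This is less than $m$ for $m$ large, and we conclude by induction. ∎

**Proposition 3.** *For every $e$ there is an $n$ such that every closed point of $X$ of ramification index at most $e$ is equivalent to a combination of closed points of degree at most $n$.*

*Proof.* For $j\le e$, let $W_j$ be a projective resolution of $\mathrm{Sym}^jX$ that is an isomorphism over the locus of reduced cycles. The incidence correspondence gives a homomorphism $CH_0(W_j)\to CH_0(X)$. It sends a closed point of degree $m$ to a combination of closed points of degree at most $jm$.

Let $x$ have ramification index $j$, and let $L_0$ be the maximal unramified subextension of $K(x)$. Then $x$ defines a closed point of degree $j$ on $X_{L_0}$, hence a point of $W_j(L_0)$. The class of this point maps to that of $x$. Apply Lemma 7 to the $W_j$. ∎

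The following fact is known (see [21, §1]).

**Lemma 8.** *For every $L$ and every $n\geq1$, the map $X(L)\to CH_0(X)/n$ has finite image.*

*Proof.* We may assume $L=K$. By compactness it suffices to show that the map is constant near each $x_0\in X(K)$. Let $X'$ be the blow-up of $x_0$, with exceptional divisor $E$, and let $\xi\in E(K)$.

In a suitable projective embedding of $X'$, choose a smooth curve section through $\xi$ that is transverse to $E$. For $x\in X'(K)$ near $\xi$, there is a nearby smooth curve section $C_x$ through $x$. It meets $E$ in a rational point $\xi_x$ near $\xi$.

In the family of Jacobians of these curves, the class of $x-\xi_x$ tends to the origin as $x$ tends to $\xi$. Multiplication by $n$ is étale, so this class is divisible by $n$ for $x$ close to $\xi$. As $E(K)$ is compact, $x-x_0\in nCH_0(X)$ for all $x$ near $x_0$. ∎

## 4. Comparison with the Albanese map

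Let $C$ be a smooth projective curve with a rational point $c_0$, and let $J$ be its Jacobian. The group $J(K)$ has a subgroup of finite index that the logarithm identifies with a lattice in $\mathrm{Lie}\,J$. Therefore every homomorphism $\chi:J(K)\to\mathbf Z_p$ has the form $\mathrm{Tr}\langle\omega_C,\log(\cdot)\rangle$ for a unique regular form $\omega_C$. For rational points $c$ in an open rigid disc containing $c_0$,
$$\chi(c-c_0)=\mathrm{Tr}\int_{c_0}^c\omega_C,\tag{3}$$
where the integral is the primitive taken term by term [14, §3].

**Lemma 9.** *Let $X$ be a surface and let $\chi:A_0(X)\to\mathbf Z_p$ be a homomorphism. After a finite extension of $K$, there are a point $o\in X(K)$ and an algebraic 1-form $\omega$ on an étale neighbourhood of $o$ such that $F(x)=\chi(x-o)$ is $\mathbf Q_p$-analytic near $o$ and $dF=\mathrm{Tr}\,\omega$.*

Here $\chi$ is composed with the norm when $K$ is extended.

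*Proof.* By general projection, $X$ is birational to a surface $P(x,y,z)=0$ of degree $n$, with $P$ monic of degree $n$ in $z$. After extending $K$, take as origin a general rational point $o$. Then the birational map is an isomorphism at $o$, we have $P_z(o)\ne0$, and the sections by planes close to $x=0$ or to $y=0$ are geometrically integral.

Solve for $z=z(x,y)$ on a small rigid bidisc on which $P_z$ is invertible. Let $\Delta\times\Delta$ be the set of rational points of a smaller bidisc. Let $\mathcal Q$ be the $K$-space of polynomials in two variables of degree at most $n-3$. The regular forms on the normalization of an integral plane curve of degree $n$ are given by adjoint polynomials, which lie in $\mathcal Q$.

By (3), for each $x\in\Delta$ there is therefore a $Q_x\in\mathcal Q$ with
$$F(x,y)=F(x,0)+\mathrm{Tr}\int_0^y\alpha(x,y)\,dy,\qquad\alpha(x,y)=Q_x(y,z)/P_z.\tag{4}$$
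We shall prove that $Q_x$ depends algebraically on $x$.

Fix $b\in\Delta$ and a polynomial $\nu\in K+Kx$. For small $\epsilon\in\mathbf Q_p$, apply (3) to the section by the plane $y=b+\epsilon\nu(x)$. We get $c_\epsilon\in\mathbf Q_p$ and $G_\epsilon\in\mathcal Q$ with
$$F\big(x,b+\epsilon\nu(x)\big)=c_\epsilon+\mathrm{Tr}\int_0^x G_\epsilon(x,z)\,\frac{dx}{P_z}\qquad(x\in\Delta),\tag{5}$$
the integrand being evaluated along that section.

The right side of (5) is $\mathbf Q_p$-linear in $(c_\epsilon,G_\epsilon)$. For $\epsilon=0$, this linear map to functions on $\Delta$ is injective, since the section is integral of degree $n$. So we can choose finitely many values of $x$ at which (5) is an invertible linear system. The coefficients of this system are analytic in $\epsilon$, and by (4) so are its left sides. Hence $c_\epsilon$ and $G_\epsilon$ are analytic near $\epsilon=0$.

Put $h(x)=\alpha(x,b)$. Differentiating (5) at $\epsilon=0$ gives
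$$\mathrm{Tr}\big(\nu(x)h(x)\big)=\text{constant}+\mathrm{Tr}\int_0^xR_\nu\,dx,\tag{6}$$
where $R_\nu$ is a polynomial in $x$, $z(x,b)$ and $1/P_z$.

Let $(e_i)$ and $(e_i^*)$ be bases of $K$ over $\mathbf Q_p$, dual for the trace. Use (6) with $\nu=e_i$ and $\nu=e_ix$. It shows that $h$ is $\mathbf Q_p$-analytic and that, for $v\in K$,
$$dh(v)=\sum_ie_i^*\,\mathrm{Tr}(R_{e_i}v),\qquad d(xh)(v)=\sum_ie_i^*\,\mathrm{Tr}(R_{e_ix}v).$$
In the identity $hv=d(xh)(v)-x\,dh(v)$, take $v=e_j$, multiply by $e_j^*$ and sum over $j$. Since $\sum_je_je_j^*=1$, we obtain
$$h=\sum_ie_i^*\,(R_{e_ix}-xR_{e_i}).$$
Thus $\alpha(x,b)$ is an algebraic power series in $x$, for every $b\in\Delta$.

The section $x=0$ is integral of degree $n$. So there are $b_1,\dots,b_s\in\Delta$ such that evaluation at the points $(b_i,z(0,b_i))$ is an isomorphism $\mathcal Q\to K^s$. By Cramer's rule, the coefficients of $Q_x$ are algebraic power series in $x$ near $0$. So $\alpha$ is an algebraic power series in $x$ and $y$.

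Exchanging $x$ and $y$ gives a second algebraic power series $\beta$. By (4) and its analogue, $F$ is analytic and $dF=\mathrm{Tr}(\beta\,dx+\alpha\,dy)$. Algebraic power series are regular functions on an étale neighbourhood of $o$, so $\omega=\beta\,dx+\alpha\,dy$ is the required form. ∎

**Proposition 4.** *For every prime $\ell$, every homomorphism $\chi:A_0(X)\to\mathbf Z_\ell$ vanishes on $T(X)$.*

*Proof.* Any finite set of closed points of $X$ lies on a smooth complete intersection in $X$ of any given positive dimension [1]. For a curve $C$, the group $A_0(C)$ has a subgroup of finite index isomorphic to some $\mathbf Z_p^r$. This gives $\chi=0$ when $\ell\ne p$.

Let $\ell=p$. The case $d=1$ is trivial. A smooth complete intersection surface in $X$ has the same Albanese variety as $X$, so we may assume $d=2$.

We may replace $X$ by a smooth projective generically finite cover, defined over a finite extension of $K$. Indeed, pull-back preserves Albanese kernels, and its composite with push-forward is multiplication by the degree. By Lemma 9, we may thus assume that there are a point $o\in X(K)$ and a rational 1-form $\omega$, regular at $o$, such that $\omega|_C=\omega_C$ for every smooth curve $C$ through $o$.

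The form $\omega$ is regular. Otherwise, a general curve of high degree through $o$ would cross a polar component transversally, in a direction where the leading coefficient of $\omega$ is non-zero, and $\omega_C$ would have a pole.

So $\omega$ comes from $\mathrm{Alb}_X$. The homomorphisms $\chi$ and $\mathrm{Tr}\langle\omega,\log\mathrm{alb}(\cdot)\rangle$ agree on $A_0(C)$ for every smooth curve $C$ through $o$. Hence they agree on $A_0(X)$. ∎

## 5. Consequences and complements

**Theorem 1.** *For any $X$, the following conditions are equivalent:*

*(a) $T(X)$ is the direct sum of a finite group and a divisible group;*

*(b) $CH_0(X)/p$ is finite;*

*(c) $CH_0(X)/p$ is generated by closed points of bounded ramification index.*

*Proof.* The image $B$ of $A_0(X)$ in $\mathrm{Alb}_X(K)$ has finite index, as one sees on a smooth curve section. So $B$ is the sum of a finite group and some $\mathbf Z_p^r$. Hence (a) implies (b), and (b) clearly implies (c).

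The field $K$ has finitely many extensions of each degree. So Proposition 3 and Lemma 8 give:

$(**)$ For all $e$ and $n$, the closed points of ramification index at most $e$ generate a finite subgroup of $CH_0(X)/n$.

In particular (c) implies (b).

Assume (b). For a prime $\ell\ne p$, Gabber's theorem [13] provides an alteration $X'\to X$ of degree prime to $\ell$ such that $X'$ has a regular projective model. Such an $X'$ satisfies (R), by the valuative criterion of properness. By Proposition 2 and $(**)$, the group $CH_0(X')/\ell$ is finite, and so is its quotient $CH_0(X)/\ell$.

Thus the $\ell$-adic completion $\widehat{A_0(X)}$ is a finitely generated $\mathbf Z_\ell$-module for every prime $\ell$. The exact sequences
$$B[\ell^m]\longrightarrow T(X)/\ell^m\longrightarrow A_0(X)/\ell^m\tag{7}$$
show that $\widehat{T(X)}\to\widehat{A_0(X)}$ has finite kernel. By Proposition 4 its image is torsion. So $\widehat{T(X)}$ is finite.

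Saito and Sato [19] prove that $A_0/\ell=0$ for almost all $\ell$ for a variety with a projective strictly semistable model. By de Jong's alterations [9], the same holds for $X$. By (7), $T(X)/\ell=0$ for almost all $\ell$.

It follows that the order of $T(X)/n$ is bounded independently of $n$. Choose $N$ for which it is largest. Then $NT(X)$ is divisible and of finite index. A divisible subgroup is a direct summand, which gives (a). ∎

**Theorem 2.** *Assume (U). Then, for every finite extension $K$ of $\mathbf Q_p$ and every smooth, projective, geometrically integral $K$-variety $X$:*

*(i) $CH_0(X)$ is generated by closed points of bounded degree;*

*(ii) $CH_0(X)/n$ is finite for every $n\ge1$;*

*(iii) $T(X)$ is the direct sum of a finite group and a divisible group.*

*Proof.* Propositions 1, 2 and 3 give (i). Assertion (ii) follows from $(**)$, and (iii) from Theorem 1. ∎

**Theorem 3.** *Assume (U). Then $A_0(X)$ is finite for every smooth projective rationally connected variety $X$ over $K$.*

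*Proof.* The decomposition of the diagonal [3] shows that $A_0(X)$ is killed by some $n\ge1$. So it embeds in $CH_0(X)/n$, which is finite by Theorem 2. ∎

**Theorem 4.** *The conclusions of Theorems 2 and 3 hold without (U) for every $X$ satisfying (R). This includes all varieties with a regular proper model, and in particular all surfaces.*

*Proof.* Hypothesis (U) was used only through Proposition 1. A finite affine cover of a regular proper model gives (R). Surfaces have such a model by Cossart and Piltant [7]. ∎

*Example.* A product of elliptic curves with good supersingular reduction has a smooth model. So its Albanese kernel is the sum of a finite group and a divisible group, whatever the ramification of $K$. The result of [12] allows at most one supersingular factor.

It remains to situate (U). Local uniformization over $\mathbf F_p$ would make every valuation ring of characteristic $p$ a filtered colimit of smooth algebras. The ultraproduct argument at the start of Lemma 1, applied to $Z=\{z^p=f\}$, would then give (U). For $\dim P\le3$, the assertion of (U) follows from [7] by noetherian induction. Resolution of singularities in large characteristic is the subject of [16], which is not used here.

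A counterexample to Colliot-Thélène's conjecture would therefore disprove local uniformization in equal characteristic $p$, already for a hypersurface $z^p=f$.

## Bibliographical references

[1] A. Altman and S. Kleiman, *Bertini theorems for hypersurface sections containing a subscheme*, Comm. Algebra **7** (1979).

[2] B. Antieau and R. Datta, *Valuation rings are derived splinters*, Math. Z. **299** (2021).

[3] S. Bloch and V. Srinivas, *Remarks on correspondences and algebraic cycles*, Amer. J. Math. **105** (1983).

[4] S. Bosch, W. Lütkebohmert and M. Raynaud, *Néron models*, Springer, 1990.

[5] J.-L. Colliot-Thélène, *Hilbert's theorem 90 for $K_2$, with application to the Chow groups of rational surfaces*, Invent. Math. **71** (1983).

[6] J.-L. Colliot-Thélène, *L'arithmétique du groupe de Chow des zéro-cycles*, J. Théor. Nombres Bordeaux **7** (1995).

[7] V. Cossart and O. Piltant, *Resolution of singularities of arithmetical threefolds*, J. Algebra **529** (2019).

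[8] C. S. Dalawat, *Le groupe de Chow d'une surface rationnelle sur un corps local*, arXiv, February 2003.

[9] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS **83** (1996).

[10] H. Esnault and M. Kerz, *A finiteness theorem for Galois representations of function fields over finite fields (after Deligne)*, Acta Math. Vietnam. **37** (2012).

[11] O. Gabber, Q. Liu and D. Lorenzini, *The index of an algebraic variety*, Invent. Math. **192** (2013).

[12] E. Gazaki and I. Leal, *Zero-cycles on a product of elliptic curves over a $p$-adic field*, arXiv:1802.03823.

[13] L. Illusie and M. Temkin, *Gabber's modification theorem (log smooth case)*, Exposé X, Astérisque **363–364** (2014).

[14] E. Katz, J. Rabinoff and D. Zureick-Brown, *Uniform bounds for the number of rational points on curves of small Mordell–Weil rank*, Duke Math. J. **165** (2016).

[15] J. Kollár and E. Szabó, *Rationally connected varieties over finite fields*, Duke Math. J. **120** (2003).

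[16] A. Perry and S. Schreieder, *Resolution of singularities in large characteristic*, in *Report on the first Jane Street Math+AI Workshop*, arXiv:2612.50916.

[17] B. Poonen, *Bertini theorems over finite fields*, Ann. of Math. **160** (2004).

[18] W. Raskind and M. Spiess, *Milnor $K$-groups and zero-cycles on products of curves over $p$-adic fields*, Compositio Math. **121** (2000).

[19] S. Saito and K. Sato, *A finiteness theorem for zero-cycles over $p$-adic fields*, Ann. of Math. **172** (2010).

[20] M. Temkin, *Inseparable local uniformization*, J. Algebra **373** (2013).

[21] O. Wittenberg, *Zéro-cycles sur les fibrations au-dessus d'une courbe de genre quelconque*, Duke Math. J. **161** (2012).
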